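\documentclass{article}

\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}{Problem}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hN}{\widehat{N}}

\begin{document}

\title{Coherence of Cubulated Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine which cubulated word-hyperbolic groups are coherent. Up to finite index, the infinite ones are exactly those that map onto $\Z$ with kernel a free product of finitely many closed surface groups and a free group. In particular, a coherent cubulated hyperbolic group has virtual cohomological dimension at most three, and a locally quasiconvex one has dimension at most two. The proof amalgamates the group with a fibred group along a quasiconvex free subgroup that carries all the first $L^2$-homology.
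\end{abstract}

\section{Introduction}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented. Three-manifold groups and free-by-cyclic groups are coherent \cite{Sco73, FH99}. A word-hyperbolic group is \emph{locally quasiconvex} if its finitely generated subgroups are quasiconvex, and such groups are coherent as well. Among hyperbolic groups, both properties have only been observed in low dimensions. In high dimensions, incoherence has been established one family at a time.

The subject of this paper is the following problem. We refer to D.\ Wise's survey \cite{Wi20} for this circle of questions.

\begin{problem}\label{main.problem}
Let $G$ be a word-hyperbolic group.
\begin{enumerate}
\item (Dimension.) If $G$ is coherent, is its virtual cohomological dimension at most three? If $G$ is locally quasiconvex, is it at most two?
\item (Structure.) Is coherence of $G$ detected by second $L^2$-Betti numbers, and what do the coherent groups look like?
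\end{enumerate}
\end{problem}

We solve the problem when $G$ is \emph{cubulated}, that is, when $G$ acts properly and cocompactly on a CAT(0) cube complex. We do not solve it for other hyperbolic groups.

\subsection{Main Results}

A subgroup $K$ of a group $G$ is called a \emph{fibre} if it is infinite, finitely generated, and normalized by an element $s\in G$ no non-trivial power of which lies in $K$. In that case $\langle K,s\rangle\cong K\rtimes\Z$. Free groups are allowed to have infinite rank.

\begin{theorem}[Virtual fibring up to a free factor]\label{thm:structure}
Let $H$ be an infinite finitely generated subgroup of a cubulated hyperbolic group. Then $H$ has a finite index subgroup $H_0$ with an epimorphism $H_0\to\Z$ whose kernel is a free product
\[ N_1\ast\dots\ast N_r\ast F, \qquad r\geq 0,\]
where $F$ is free and each $N_i$ is a one-ended fibre in $H_0$.

Moreover, if every $N_i$ is finitely presented, then so is $H$.
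\end{theorem}

\begin{theorem}[Characterization of coherence]\label{thm:coherence}
For an infinite cubulated hyperbolic group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is coherent.
\item $\bt_2(H)=0$ for every finitely generated subgroup $H$ of $G$.
\item A finite index subgroup of $G$ maps onto $\Z$ with kernel a free product of finitely many closed surface groups and a free group.
\end{enumerate}
If these conditions hold, then $\vcd G\leq 3$, and either $G$ is virtually free-by-cyclic or $G$ contains the fundamental group of a closed hyperbolic $3$-manifold.
\end{theorem}

The bound on the dimension is attained by closed hyperbolic $3$-manifold groups.

\subsection{History and Motivation}

The first incoherent Kleinian groups in dimension four are due to M.\ Kapovich and L.\ Potyagailo \cite{KP91}, and cocompact examples to B.\ Bowditch and G.\ Mess \cite{BM94}. It is conjectured that every lattice in $SO(n,1)$ with $n\geq4$ is incoherent. This is known for most arithmetic lattices and for the standard hybrids \cite{KPV08, Ka13}. Those proofs locate fibred $3$-manifolds meeting along a surface, so they depend on the presence of special submanifolds.

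A second approach uses $L^2$-homology. D.\ Kielak proved that an infinite finitely generated virtually RFRS group with $\bt_1=0$ virtually maps onto $\Z$ with finitely generated kernel \cite{Ki20}. This gives incoherence when $\bt_1=0<\bt_2$. It is also the case $\bt_1(H)=0$ of the decomposition in Theorem~\ref{thm:structure}.

In dimension two much more is known. Kielak and M.\ Linton showed that a two-dimensional cubulated hyperbolic group with $\bt_2=0$ is virtually free-by-cyclic \cite{KL24}. A.\ Jaikin-Zapirain and Linton showed that vanishing of $\bt_2$ gives homological coherence for two-dimensional locally indicable groups \cite{JL25}. A recent preprint of S.\ Fisher, Linton and P.\ S\'anchez-Peralta \cite{FLS} proves that a two-dimensional virtually RFRS group is coherent exactly when $\bt_2=0$. We quote that preprint from memory and do not use it. The two-dimensional case of Theorem~\ref{thm:coherence} belongs to these authors, and their arguments may overlap with Section~\ref{sec.kernel}. What is new here, to our knowledge, is the treatment of arbitrary dimension, and with it the dimension bounds.

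One step of our proof uses the principle behind E.\ Mart\'inez-Pedroza's combination theorems \cite{MP09}, which goes back to M.\ Gromov \cite{Gr87} and R.\ Gitik \cite{Gi99}. After passing to deep enough subgroups, normal forms trace broken paths with long sides, and such paths are uniform quasi-geodesics. The subgroups therefore generate the expected amalgam, and it is quasiconvex. We need only the case of cyclic subgroups. The point is that passing to deep subgroups improves the geometry without changing the $L^2$-homology. Thus every finitely generated subgroup, however distorted, has its first $L^2$-homology carried by a quasiconvex free subgroup. We then glue along this subgroup to kill $\bt_1$ and apply Kielak's theorem. The idea of enlarging a group along a quasiconvex free subgroup in order to make it fibre is taken from Kielak and Linton \cite{KL24}.

\subsection{Sample Applications}

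\begin{corollary}[High dimension]\label{cor:manifolds}
Every cubulated hyperbolic group $G$ with $\vcd G\geq4$ is incoherent. In particular, a closed aspherical manifold of dimension at least four with cubulated hyperbolic fundamental group has incoherent fundamental group.
\end{corollary}

This proves the conjecture above for all cubulated cocompact lattices, with no assumption on submanifolds. It also applies to strict hyperbolizations \cite{LR24} and to all hyperbolic Coxeter groups of dimension at least four \cite{NR03}.

A group has the \emph{Howson property} if any two finitely generated subgroups have finitely generated intersection.

\begin{corollary}[Local quasiconvexity]\label{cor:howson}
For an infinite cubulated hyperbolic group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is locally quasiconvex.
\item $G$ has the Howson property.
\item $G$ contains no fibre.
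\end{enumerate}
If these conditions hold, then $G$ is virtually free-by-cyclic, and so $\vcd G\leq2$.
\end{corollary}

The implication $(3)\Rightarrow(1)$ uses a theorem from a preprint of Linton \cite{Li25}. Nothing else in the paper depends on that theorem.

\subsection{Outline of the Paper}

Section~\ref{sec.background} collects the results that we quote. Section~\ref{sec.free} constructs the quasiconvex free subgroup and the amalgam. Section~\ref{sec.kernel} proves Theorem~\ref{thm:structure} and a refinement of it. Section~\ref{sec.proofs} proves Theorem~\ref{thm:coherence} and the corollaries. Section~\ref{sec.questions} lists some open problems.

\section{Cubulated Hyperbolic Groups and $L^2$-Homology}\label{sec.background}

This section fixes notation and states the results used later. The theorems of Grushko, Kurosh and Stallings, and Bass--Serre theory, are used freely.

\subsection{Special Groups}

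A group is \emph{compact special} if it is the fundamental group of a compact special cube complex. Such a group is torsion-free and embeds in a right-angled Artin group \cite{HW08}. Hence it is locally indicable, and its subgroups are virtually RFRS \cite{Ag08}. The RFRS condition enters only through Theorem~\ref{thm:fibring}.

\begin{theorem}[I.\ Agol \cite{Ag13}]
Every cubulated hyperbolic group is virtually compact special.
\end{theorem}

All the statements of the introduction are insensitive to passing to finite index subgroups. So \emph{from now on $G$ is an infinite, hyperbolic, compact special group}. In particular, $G$ is torsion-free and does not contain $\Z^2$.

\begin{theorem}[\cite{BF92, KM98, Wi21}]\label{thm:amalgam}
Let $G_1$ and $G_2$ be torsion-free, hyperbolic and virtually compact special. Let $E$ be a common subgroup that is quasiconvex in both groups and malnormal in $G_2$. Then $G_1\ast_EG_2$ is torsion-free, hyperbolic and virtually compact special, and $E$ is quasiconvex in it.
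\end{theorem}

Fix once and for all a hyperbolic group $A=F_k\rtimes\Z$ with $3\leq k<\infty$ \cite{BFH97}. It has a finite two-dimensional classifying space and is cubulated \cite{HaW15}. All its $L^2$-Betti numbers vanish \cite{Lu02}. Like every non-elementary torsion-free hyperbolic group, it contains malnormal quasiconvex free subgroups of every finite rank \cite{IK99, KL24}.

\subsection{$L^2$-Homology}

A torsion-free virtually compact special group $\Gamma$ satisfies the strong Atiyah conjecture \cite{Sc14}. Consequently each subgroup $K\leq\Gamma$ has a \emph{Linnell skew field} $\D_K\supset\Q K$, with the following properties for $K\leq L\leq\Gamma$; see \cite{Li93} and \cite[Chapter 10]{Lu02}.
\begin{enumerate}
\item[(L1)] $\D_K\subset\D_L$, and the multiplication map $\D_K\otimes_{\Q K}\Q L\to\D_L$ is injective.
\item[(L2)] $H_j(K;\D_L)=\D_L\otimes_{\D_K}H_j(K;\D_K)$, and its dimension over $\D_L$ is $\bt_j(K)$.
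\end{enumerate}

Let $I_K$ denote the augmentation ideal of $\Q K$. For a right $\Q K$-module $M$,
\begin{equation}\label{eq:H1}
H_1(K;M)=\ker\big(M\otimes_{\Q K}I_K\to M\big).
\end{equation}
If $K$ is free with basis $Y$, then $I_K$ is a free module with basis $\{y-1: y\in Y\}$. For a skew field $\D\supset\Q K$ and $g\in K$, write $[g]=1\otimes(g-1)\in\D\otimes_{\Q K}I_K$. Since $[gh]=[g]+g[h]$, the classes of any generating set of $K$ span this left vector space.

\begin{theorem}[D.\ Gaboriau \cite{Ga02}]\label{thm:gaboriau}
If $K$ is countable and $\bt_j(K)<\infty$, then $\bt_j(K\rtimes\Z)=0$.
\end{theorem}

\subsection{Fibring and Finiteness Properties}

\begin{theorem}[Kielak \cite{Ki20} for $n=1$, Fisher \cite{Fi24}]\label{thm:fibring}
Let $n\geq1$, and let $\Gamma$ be an infinite virtually RFRS group of type $\FP_n(\Q)$ with $\bt_j(\Gamma)=0$ for all $j\leq n$. Then a finite index subgroup of $\Gamma$ maps onto $\Z$ with kernel of type $\FP_n(\Q)$.
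\end{theorem}

Recall that type $\FP_1(\Q)$ means finitely generated.

\begin{theorem}[Jaikin-Zapirain and Linton \cite{JL25}]\label{thm:JL}
A finitely generated locally indicable group $K$ with $\cd K\leq2$ and $\bt_2(K)=0$ is of type $\FP_2$.
\end{theorem}

\begin{theorem}[\cite{Bi81, BS78}]\label{thm:bieri}
Let $K$ be a finitely generated group.
\begin{enumerate}
\item $K$ is of type $\FP_\infty(\Q)$ if and only if $H_j(K;\prod\Q K)=0$ for all $j\geq1$ and all direct products of copies of $\Q K$.
\item If $K$ is of type $\FP(\Q)$, then $\cd_\Q(K\rtimes\Z)=\cd_\Q K+1$.
\item If $K$ is of type $\FP_2$ and $\chi\colon K\to\Z$ is onto, then $K$ is an HNN-extension whose base and associated subgroups are finitely generated subgroups of $\ker\chi$.
\end{enumerate}
\end{theorem}

\section{Quasiconvex Free Subgroups}\label{sec.free}

In this section $H$ is a non-trivial finitely generated subgroup of $G$, not assumed to be quasiconvex. The goal is the following statement.

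\begin{proposition}\label{prop:E}
There is a non-trivial finitely generated free subgroup $E\leq H$ such that $E$ is quasiconvex in $G$ and $H_1(E;\D_H)\to H_1(H;\D_H)$ is an isomorphism.
\end{proposition}

We first recall the estimate on broken paths, then prove the proposition, and then form the amalgam.

\subsection{Broken Paths}

\begin{lemma}\label{lem:broken}
Let $g_0,\dots,g_b$ be non-trivial elements of $G$ with $\langle g_i\rangle\cap\langle g_j\rangle=1$ for $i\neq j$. For all large $m$, the elements $g_0^m,\dots,g_b^m$ freely generate a quasiconvex subgroup of $G$.
\end{lemma}

\begin{proof}
Fix a word metric $d$ on $G$ whose Gromov products satisfy
\[(x\cdot z)_w\geq\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta.\]
The boundary points $g_i^{\pm\infty}$ are pairwise distinct. So there is $\kappa$ such that $(g_i^p\cdot g_j^q)_1\leq\kappa$ unless $i=j$ and $pq>0$. Take $m$ so large that $d(1,g_i^m)\geq2\kappa+2\delta+1$ for all $i$.

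Let $s_1\cdots s_\ell$ be a reduced word in the letters $g_i^{\pm m}$, and put $x_k=s_1\cdots s_k$. Then $(x_{k-1}\cdot x_{k+1})_{x_k}\leq\kappa$ for $0<k<\ell$. We show by induction that
\[(x_0\cdot x_{k+1})_{x_k}\leq\kappa+\delta .\]
This is clear for $k=0$. If it holds for $k-1$, then
\[(x_0\cdot x_{k-1})_{x_k}=d(x_{k-1},x_k)-(x_0\cdot x_k)_{x_{k-1}}>\kappa+\delta,\]
and the hyperbolicity inequality at $x_k$ gives it for $k$.

It follows that $d(x_0,x_{k+1})\geq d(x_0,x_k)+1$, and hence $d(x_0,x_\ell)\geq\ell$. The subgroup is therefore free on the given elements and undistorted, so it is quasiconvex.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:E}}

The space $V=\D_H\otimes_{\Q H}I_H$ is finite-dimensional and non-zero. Choose $g_0,\dots,g_b\in H$ such that $[g_0],\dots,[g_b]$ is a basis. For $g\in H$ and $m>0$,
\[[g^m]=(1+g+\dots+g^{m-1})[g]\qquad\text{and}\qquad[g^{-1}]=-g^{-1}[g].\]
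The coefficients are non-zero elements of $\Q H$, so they are invertible in $\D_H$. Thus every non-trivial power of $g_i$ spans the same line as $g_i$.

In particular $\langle g_i\rangle\cap\langle g_j\rangle=1$ for $i\neq j$. By Lemma~\ref{lem:broken}, for large $m$ the subgroup $E=\langle g_0^m,\dots,g_b^m\rangle$ is free on these generators and quasiconvex in $G$. The map $\D_H\otimes_{\Q E}I_E\to V$ takes a basis to the basis $[g_0^m],\dots,[g_b^m]$, so it is an isomorphism. The proposition follows from \eqref{eq:H1}. \qed

\subsection{The Amalgam}

Identify $E$ with a malnormal quasiconvex free subgroup of $A$ of the same rank, and put
\[\hG=G\ast_EA,\qquad \hH=H\ast_EA\ \leq\ \hG .\]

\begin{lemma}\label{lem:amalgam}
The group $\hH$ is finitely generated, torsion-free and virtually RFRS. It does not contain $\Z^2$, and $E$ is undistorted in it. Moreover $\bt_1(\hH)=0$, and $\bt_j(\hH)=\bt_j(H)$ for $j\geq2$.
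\end{lemma}

\begin{proof}
Theorem~\ref{thm:amalgam} applies to $\hG$, and this gives the first two sentences.

Consider the Mayer--Vietoris sequence of $H\ast_EA$ with coefficients in $\D=\D_{\hG}$. The homology of $A$ vanishes in all degrees. The homology of $E$ vanishes outside degree one. By Proposition~\ref{prop:E} and (L2), the map $H_1(E;\D)\to H_1(H;\D)$ is an isomorphism. Hence $H_1(\hH;\D)=0$, and $H_j(\hH;\D)\cong H_j(H;\D)$ for $j\geq2$.
\end{proof}

\section{The Kernel of a Virtual Fibration}\label{sec.kernel}

Theorem~\ref{thm:structure} is obvious when $H$ is free, so assume that it is not. Then $E$ is a proper subgroup of both $H$ and $A$.

By Lemma~\ref{lem:amalgam} and Theorem~\ref{thm:fibring}, there are a finite index subgroup $\hH_0\leq\hH$ and an epimorphism $\chi\colon\hH_0\to\Z$ whose kernel $\hN$ is finitely generated. The arguments of the next subsection apply to any such pair $(\hH_0,\chi)$. Put
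\[H_0=H\cap\hH_0,\qquad N=H\cap\hN .\]

The plan is as follows. Finite generation of $\hN$ shows that $N$ is generated by a finite set together with finitely many free subgroups coming from $E$. The choice of $E$ shows that almost all the basis elements of these free subgroups are independent. They then split off as a free factor.

\subsection{Proof of Theorem~\ref{thm:structure}}

There are four lemmas. Let $T$ be the Bass--Serre tree of $H\ast_EA$, and let $v$ be the vertex with stabilizer $H$. The edges at $v$ are the cosets $hE$ with $h\in H$.

\begin{lemma}\label{lem:generation}
The quotient $\hN\backslash T$ is finite, $\chi(H_0)\neq0$, and $N\backslash H/E$ is finite. Let $h_1,\dots,h_q$ represent these double cosets, and put $K_l=N\cap h_lEh_l^{-1}$. Then $N$ is generated by $K_1,\dots,K_q$ and a finite set $S$.
\end{lemma}

\begin{proof}
The group $\hH_0$ acts minimally on $T$. Suppose that the normal subgroup $\hN$ fixes a point. Its fixed set is then an $\hH_0$-invariant subtree, so it is all of $T$. Since $E$ is malnormal in $A$, this forces $\hN=1$, which is absurd because $\hH_0$ is not cyclic.

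So the finitely generated group $\hN$ has a unique minimal subtree, on which it acts cocompactly. By normality this subtree is $T$. Hence $\hN\backslash T$ is finite.

If $\chi(H_0)$ were zero, the $\hH_0$-orbit of $v$ would split into infinitely many $\hN$-orbits. So $\chi(H_0)\neq0$. In the quotient graph of groups for $\hN$, the image of $v$ has vertex group $N$. Its incident edges correspond to $N\backslash H/E$, and their groups are the $K_l$.

Write a finite generating set of $\hN$ in terms of stable letters and elements of the vertex groups. Let $S$ be the finite set of elements of $N$ that occur, and let $N^\circ=\langle S,K_1,\dots,K_q\rangle$. Replacing $N$ by $N^\circ$ gives a graph of groups whose fundamental group maps onto $\hN$. By the normal form theorem, the image meets $N$ in $N^\circ$. Therefore $N^\circ=N$.
\end{proof}

\begin{lemma}\label{lem:injective}
The inclusions induce an injection
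\[\bigoplus_{l=1}^qH_1(K_l;\D_N)\longrightarrow H_1(N;\D_N).\]
\end{lemma}

\begin{proof}
Let $M=\D_N\otimes_{\Q N}\Q H$, a right $\Q H$-module. By Shapiro's lemma and the double coset formula, the map in the statement is identified with $H_1(E;M)\to H_1(H;M)$.

By (L1), $M$ embeds in $\D_H$. Since $I_E$ is a free module, \eqref{eq:H1} shows that $H_1(E;M)\to H_1(E;\D_H)$ is injective. By Proposition~\ref{prop:E}, the composition
\[H_1(E;M)\longrightarrow H_1(E;\D_H)\longrightarrow H_1(H;\D_H)\]
is injective. It factors through $H_1(H;M)$, which proves the lemma.
\end{proof}

Each $K_l$ is free. Choose a basis $Y_l$ of $K_l$, and let $Y$ be the disjoint union of the sets $Y_l$.

\begin{lemma}\label{lem:freeproduct}
There is a finite subset $Y^0\subset Y$ such that
\[N=B\ast F(Y'),\qquad\text{where }B=\langle S\cup Y^0\rangle\text{ and }Y'=Y\setminus Y^0 .\]
\end{lemma}

\begin{proof}
The vector space $W=\bigoplus_l\D_N\otimes_{\Q K_l}I_{K_l}$ has a basis indexed by $Y$. Let
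\[\phi\colon W\longrightarrow\D_N\otimes_{\Q N}I_N\]
be the natural map. It sends the basis element $y$ to $[y]$.

By \eqref{eq:H1}, the subspace $\bigoplus_lH_1(K_l;\D_N)$ has codimension at most $q$ in $W$. By Lemma~\ref{lem:injective}, $\phi$ is injective on this subspace. Hence $\dim\ker\phi\leq q$.

Let $U$ be the span of the classes $[s]$ with $s\in S$. Then $\phi^{-1}(U)$ is finite-dimensional, so it lies in the span of a finite subset $Y^0\subset Y$. Define $B$ and $Y'$ as in the statement.

{\it Claim 1.} The classes $[y]$, $y\in Y'$, are linearly independent modulo the span of $\{[b]:b\in B\}$.

That span equals $U+\phi(\operatorname{span}Y^0)$. Suppose that $w\in\operatorname{span}Y'$ and $\phi(w)\in U+\phi(w_0)$ with $w_0\in\operatorname{span}Y^0$. Then $w-w_0\in\phi^{-1}(U)\subset\operatorname{span}Y^0$, and so $w=0$.

{\it Claim 2.} Let $X$ be the graph with vertex set $N/B$ and with one edge from $nB$ to $nyB$ for each $(n,y)\in N\times Y'$. Then $X$ is a tree.

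The graph is connected because $B\cup Y'$ generates $N$. A rational $1$-cycle in $X$ is a finitely supported family $(\lambda_y)_{y\in Y'}$ in $\Q N$ such that $\sum\lambda_y(y-1)$ maps to zero in $\Q[N/B]$. This means that $\sum\lambda_y(y-1)\in\Q N\cdot I_B$. Then $\sum\lambda_y[y]$ lies in the span of $\{[b]:b\in B\}$, and Claim 1 gives $\lambda_y=0$ for all $y$.

The group $N$ acts on the tree $X$ freely on edges and transitively on vertices, with vertex stabilizer $B$. Bass--Serre theory gives $N=B\ast F(Y')$.
\end{proof}

Apply Grushko's theorem to the finitely generated torsion-free group $B$. We obtain
\[N=N_1\ast\dots\ast N_r\ast F\]
with $F$ free and each $N_i$ finitely generated and one-ended.

By the Kurosh theorem, the $N$-conjugates of the $N_i$ are exactly the maximal finitely generated one-ended subgroups of $N$. So $H_0$ permutes their finitely many conjugacy classes. Each $N_i$ is therefore normalized by an element of $H_0$ on which $\chi$ is non-zero, and hence is a fibre.

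Rescale $\chi|_{H_0}$ so that it is onto $\Z$. It remains to prove the last sentence of the theorem.

\begin{lemma}\label{lem:fp}
If every $N_i$ is finitely presented, then so is $H$.
\end{lemma}

\begin{proof}
The hypothesis says that $B$ is finitely presented. Choose $t\in H_0$ with $\chi(t)=1$. The group $E_l=H_0\cap h_lEh_l^{-1}$ is free of finite rank, and $K_l=E_l\cap N$.

The free product $P_0=B\ast\langle t\rangle\ast E_1\ast\dots\ast E_q$ is finitely presented and maps onto $H_0$. Its subgroup $N_0=\langle B,K_1,\dots,K_q\rangle$ maps onto $N$. Let $P$ be the quotient of $P_0$ by the following finitely many relations, all of which hold in $H_0$.
\begin{enumerate}
\item[(a)] Each $y\in Y^0$, viewed in its group $K_l$, equals the corresponding element of $B$.
\item[(b)] For each generator $x$ of each $E_l$, a relation $x=w\,t^{\chi(x)}$ with $w\in N_0$.
\item[(c)] For each generator $b$ of $B$ and each $\epsilon=\pm1$, a relation $t^\epsilon bt^{-\epsilon}=w$ with $w\in N_0$.
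\item[(d)] For each $l$ and each $\epsilon=\pm1$, write $t^\epsilon h_lE=nh_{l'}E$ with $n\in N$. Conjugation by $n^{-1}t^\epsilon$ in $H_0$ is an isomorphism $\alpha\colon E_l\to E_{l'}$ taking $K_l$ onto $K_{l'}$. Lift $n$ to $\tilde n\in N_0$, and impose $t^\epsilon xt^{-\epsilon}=\tilde n\,\alpha(x)\,\tilde n^{-1}$ for each generator $x$ of $E_l$.
\end{enumerate}

Let $N_P$ be the image of $N_0$ in $P$. By (c) and (d) it is normalized by $t$, and by (b) we have $P=N_P\langle t\rangle$. By (a), the natural map $B\ast F(Y')\to N_P$ is onto. Its composition with $N_P\to N$ is an isomorphism by Lemma~\ref{lem:freeproduct}, so $N_P\to N$ is an isomorphism. Hence $P\to H_0$ is an isomorphism. Thus $H_0$ and $H$ are finitely presented.
\end{proof}

\subsection{A Refinement}

\begin{proposition}\label{prop:refinement}
Let $H$ be a non-trivial subgroup of $G$ of type $\FP(\Q)$, with $\bt_j(H)=0$ for all $j\geq2$.
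\begin{enumerate}
\item In Theorem~\ref{thm:structure} one can arrange that each $N_i$ is of type $\FP(\Q)$ and satisfies $\cd_\Q N_i<\cd_\Q H$.
\item If $\cd_\Q H\leq2$, then $H$ is hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $H$ is not free. The group $\hH$ is of type $\FP(\Q)$, and by Lemma~\ref{lem:amalgam} all its $L^2$-Betti numbers vanish. By Theorem~\ref{thm:fibring} with $n=\cd_\Q\hH$, we can choose $(\hH_0,\chi)$ so that $\hN$ is of type $\FP(\Q)$.

(1) Let $K_l^0$ be the finitely generated free group on $Y_l\cap Y^0$. Consider the standard presentation of $\hN$ as the fundamental group of the graph of groups in Lemma~\ref{lem:generation}, with $N$ presented as $B\ast F(Y')$. The underlying graph is bipartite, so no edge is a loop.

A generator $y\in Y'\cap Y_l$ occurs in exactly one relation. This relation comes from the $l$-th edge and expresses $y$ in terms of the other generators. Delete all these generators and relations. The result presents $\hN$ as a graph of groups in which $N$ is replaced by $B$ and each $K_l$ by $K_l^0$. After collapsing the edges not incident to $B$, all edge groups are finitely generated free groups.

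Let $M=\prod\Q\hN$ be any direct product. For $j\geq1$, the groups $H_j(K_l^0;M)$ and $H_j(\hN;M)$ vanish, because these groups are of type $\FP(\Q)$. The Mayer--Vietoris sequence gives $H_j(B;M)=0$. Since $\prod\Q B$ is a direct summand of the $\Q B$-module $M$, Theorem~\ref{thm:bieri}(1) shows that $B$ is of type $\FP(\Q)$. So is its retract $N_i$. As $H$ contains a subgroup $N_i\rtimes\Z$, Theorem~\ref{thm:bieri}(2) gives $\cd_\Q N_i<\cd_\Q H$.

(2) In this case $\cd_\Q\hH\leq2$, so $\cd_\Q\hN\leq1$ by Theorem~\ref{thm:bieri}(2). A torsion-free group of rational dimension at most one is free \cite{Du79}. Hence $\hH_0$ is the mapping torus of an automorphism of a finitely generated free group. It does not contain $\Z^2$, so it is hyperbolic by P.\ Brinkmann's theorem \cite{Br00}.

Thus $\hH$ is hyperbolic, and the undistorted subgroup $E$ is quasiconvex in it. In a splitting of a hyperbolic group over a quasiconvex subgroup, the vertex groups are quasiconvex \cite{Bo98}. Therefore $H$ is hyperbolic.
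\end{proof}

\section{Proofs of the Coherence Theorem and Applications}\label{sec.proofs}

By Theorem~\ref{thm:structure}, coherence is decided by the one-ended fibres. The first subsection shows that the absence of $\Z^2$ severely restricts such fibres. The second proves Theorem~\ref{thm:coherence}, and the third proves the corollaries.

\subsection{Fibres}

A closed surface subgroup of $G$ has negative Euler characteristic. If $P$ is such a subgroup and $P\rtimes\Z\leq G$, then $P\rtimes\Z$ is the fundamental group of an atoroidal surface bundle. By Thurston's hyperbolization theorem it is a closed hyperbolic $3$-manifold group. By Mostow rigidity its outer automorphism group is finite. Surfaces and $3$-manifolds may be non-orientable.

\begin{lemma}\label{lem:surface}
A one-ended fibre $K\leq G$ that is itself a hyperbolic group is a closed surface group.
\end{lemma}

\begin{proof}
Let $s$ be as in the definition of a fibre. Suppose that $k^{-1}s^m$ normalizes an infinite cyclic subgroup $C\leq K$, for some $k\in K$ and $m>0$. Then $(k^{-1}s^m)^2$ and $C$ generate a copy of $\Z^2$, which is impossible. So no conjugacy class of infinite cyclic subgroups of $K$ is periodic under $s$.

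In particular $\operatorname{Out}(K)$ is infinite, so $K$ splits over a cyclic subgroup \cite{Pa91, BF95}. If $K$ is not a surface group, then its canonical JSJ decomposition \cite{Bo98} is non-trivial and invariant under automorphisms. Its edge groups are infinite cyclic and form finitely many conjugacy classes, which are therefore periodic. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:dimension}
Let $M\leq G$ be a fibre. Suppose that $M=K\rtimes\langle u\rangle$, where $u$ has infinite order and $K$ is a free product of a free group and a possibly infinite family $(K_\alpha)$ of closed surface groups. Then $\cd M\leq2$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the set of $K$-conjugates of the $K_\alpha$. These are the maximal finitely generated one-ended subgroups of $K$, so $M$ permutes them and $u$ permutes the indices $\alpha$. Distinct members of $\mathcal N$ intersect trivially.

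For $P\in\mathcal N$, let $R_P$ be the normalizer of $P$ in $M$. Then $R_P\cap K=P$. Call $P$ \emph{periodic} if its $K$-conjugacy class has finite $u$-orbit. In that case $R_P\cong P\rtimes\Z$ is a closed hyperbolic $3$-manifold group.

{\it Claim 1.} There are only finitely many $K$-conjugacy classes of periodic members of $\mathcal N$.

Since $M$ is finitely generated, $H_1(K;\Q)$ is a finitely generated $\Q[u^{\pm1}]$-module. Its torsion submodule therefore has finite dimension over $\Q$. This submodule contains the direct sum of the non-zero spaces $H_1(K_\alpha;\Q)$ over the periodic $K_\alpha$.

{\it Claim 2.} Every subgroup $Q\leq M$ isomorphic to a closed hyperbolic $3$-manifold group lies in $R_P$ for some periodic $P$.

Let $Q_0\leq Q$ be the orientation subgroup, and put $L=Q_0\cap K$. Since $\cd K\leq2$, we have $Q_0=L\rtimes\langle w\rangle$ with $w$ of infinite order. The Wang sequence embeds $H_3(Q_0;\Q)=\Q$ into the $w$-invariant part of $H_2(L;\Q)$. By the Kurosh theorem,
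\[H_2(L;\Q)=\bigoplus_{P\in L\backslash\mathcal N}H_2(L\cap P;\Q),\]
and $w$ permutes the summands.

A non-zero invariant class has finite, $w$-invariant support. So there is $P\in\mathcal N$ with $H_2(L\cap P;\Q)\neq0$ that is normalized by some $w'\in Q_0\setminus L$. In particular $P$ is periodic.

Infinite index subgroups of $P$ are free, so $L\cap P$ has finite index in $P$. Hence $(L\cap P)\rtimes\langle w'\rangle$ has finite index in $R_P$. It has cohomological dimension three, so it also has finite index in $Q_0$ by R.\ Strebel's theorem \cite{St77}.

Thus $Q$ and $R_P$ are commensurable. For $x\in Q$, the group $xR_Px^{-1}\cap R_P$ has finite index in $R_P$. Intersecting with $K$ gives $xPx^{-1}\cap P\neq1$. Therefore $xPx^{-1}=P$, which proves the claim.

{\it Claim 3.} No member of $\mathcal N$ is periodic.

By Claim 2, the groups $R_P$ with $P$ periodic are exactly the maximal closed hyperbolic $3$-manifold subgroups of $M$. By Claim 1, they form finitely many conjugacy classes in $M$.

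Let $s$ normalize $M$ as in the definition of a fibre. Then $s$ permutes these classes. If $P$ is periodic, it follows that $R_P$ is normalized by an element of $Ms^m$ for some $m>0$. Since $\operatorname{Out}(R_P)$ is finite, $R_P$ is centralized by an element of $Ms^{m'}$ for some $m'>0$. This produces a copy of $\Z^2$ in $G$, a contradiction.

To finish, let $V$ be any $\Z M$-module. Since $\cd K\leq2$, the Wang sequence identifies $H^3(M;V)$ with the cokernel of $u-1$ acting on
\[H^2(K;V)=\prod_\alpha H^2(K_\alpha;V).\]
By Claim 3, every orbit of $u$ on the set of factors is infinite. The equation $(u-1)x=y$ can then be solved recursively along each orbit, in both directions. So $H^3(M;V)=0$, and $\cd M\leq2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coherence}}

We prove $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(1)$.

\begin{lemma}
If $G$ is coherent, then $\bt_2(H)=0$ for every finitely generated $H\leq G$.
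\end{lemma}

\begin{proof}
Assume $H\neq1$ and apply Theorem~\ref{thm:structure}. The groups $N_i$ are finitely presented, so the kernel $N$ satisfies $\bt_2(N)=\sum_i\bt_2(N_i)<\infty$. Theorem~\ref{thm:gaboriau} gives $\bt_2(H_0)=0$, and hence $\bt_2(H)=0$.
\end{proof}

\begin{lemma}\label{lem:allvanish}
If $G$ satisfies condition (2), then $\bt_j(K)=0$ for every subgroup $K\leq G$ and every $j\geq2$.
\end{lemma}

\begin{proof}
Put $\D=\D_G$. Homology commutes with directed unions, so $H_2(K;\D)=0$ for all $K\leq G$.

Cutting a compact special cube complex along hyperplanes gives a finite hierarchy of splittings of $G$ that ends in trivial groups. We prove the lemma for all subgroups of a group in this hierarchy, by induction from the bottom.

Such a subgroup $K$ acts on the tree of the corresponding splitting. By induction, the lemma holds for the vertex stabilizers $K_x$ and the edge stabilizers $K_e$. For $j\geq3$, the exact sequence
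\[\bigoplus_xH_j(K_x;\D)\longrightarrow H_j(K;\D)\longrightarrow\bigoplus_eH_{j-1}(K_e;\D)\]
gives $H_j(K;\D)=0$.
\end{proof}

\begin{lemma}\label{lem:FPfibres}
If $G$ satisfies condition (2), then every one-ended fibre $K\leq G$ of type $\FP(\Q)$ is a closed surface group.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:allvanish}, Proposition~\ref{prop:refinement} applies to $K$. We use induction on $\cd_\Q K$. If $\cd_\Q K\leq2$, then $K$ is hyperbolic, and Lemma~\ref{lem:surface} applies.

Suppose that $\cd_\Q K\geq3$. A finite index subgroup $K_0\leq K$ has the form
\[(N_1\ast\dots\ast N_r\ast F)\rtimes\Z,\]
where the $N_i$ are one-ended fibres of type $\FP(\Q)$ and of smaller dimension. By induction they are closed surface groups.

The group $K$ has only finitely many subgroups of each finite index. So $K_0$ is normalized by a non-trivial power of the element $s$ that makes $K$ a fibre, and $K_0$ is a fibre too. Lemma~\ref{lem:dimension} gives $\cd K_0\leq2$, a contradiction.
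\end{proof}

The implication $(2)\Rightarrow(3)$ now follows. The group $G$ is of type $\FP(\Q)$, and by Lemma~\ref{lem:allvanish} we may apply Proposition~\ref{prop:refinement}(1) with $H=G$. The resulting factors $N_i$ are closed surface groups by Lemma~\ref{lem:FPfibres}.

\begin{lemma}
If $G$ satisfies condition (3), then $G$ is coherent.
\end{lemma}

\begin{proof}
After passing to a finite index subgroup, assume that $G=N\rtimes\Z$, where $N$ is a free product of closed surface groups and a free group. By the Kurosh theorem, every subgroup of $N$ is a free product of the same kind, possibly with infinitely many factors. So every subgroup of $N$ has $\bt_2=0$, and every finitely generated subgroup of $N$ is finitely presented.

By the last sentence of Theorem~\ref{thm:structure}, it suffices to show that every fibre $M\leq G$ is finitely presented. This is clear if $M\leq N$.

Otherwise $M=K\rtimes\Z$ with $K=M\cap N$. Lemma~\ref{lem:dimension} gives $\cd M\leq2$, and Theorem~\ref{thm:gaboriau} gives $\bt_2(M)=0$. Since $M$ is locally indicable, it is of type $\FP_2$ by Theorem~\ref{thm:JL}. By Theorem~\ref{thm:bieri}(3), $M$ is an HNN-extension whose base and associated subgroups are finitely generated subgroups of $N$. The base is finitely presented, and hence so is $M$.
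\end{proof}

Finally, suppose that condition (3) holds. The kernel has cohomological dimension at most two, so $\vcd G\leq3$. If the kernel has no surface factor, then $G$ is virtually free-by-cyclic. If it has a surface factor $P$, then $P$ is periodic, because there are only finitely many such factors. So $G$ contains the closed hyperbolic $3$-manifold group $P\rtimes\Z$. This completes the proof of Theorem~\ref{thm:coherence}. \qed

\subsection{Proofs of the Corollaries}

Corollary~\ref{cor:manifolds} is immediate from Theorem~\ref{thm:coherence}, since the fundamental group of a closed aspherical $n$-manifold has cohomological dimension $n$.

\begin{proof}[Proof of Corollary~\ref{cor:howson}]
The intersection of two quasiconvex subgroups is quasiconvex, hence finitely generated. So (1) implies (2).

Suppose that $K$ is a fibre, normalized by $s$, and take $1\neq x\in K$. By Lemma~\ref{lem:broken}, the elements $x^m$ and $s^m$ freely generate a subgroup for large $m$. This subgroup meets $K$ in the normal closure of $x^m$ in $\langle x^m,s^m\rangle$, which has infinite rank. So (2) implies (3).

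Assume (3). Then $r=0$ in Theorem~\ref{thm:structure} applied to $H=G$. Hence a finite index subgroup $G_0\leq G$ is free-by-cyclic, and $\vcd G\leq2$.

Linton's theorem \cite{Li25} states that a finitely generated mapping torus of a free group is hyperbolic relative to a finite collection of mapping tori of finitely generated free groups, and that all its finitely generated subgroups are relatively quasiconvex. Apply it to $G_0$. Each peripheral subgroup has $\bt_1=0$ \cite{Lu02}. By Theorem~\ref{thm:fibring}, it either is cyclic or contains a fibre, so by (3) it is cyclic. When the peripheral subgroups are cyclic, finitely generated relatively quasiconvex subgroups are undistorted \cite{Hr10}. Thus $G_0$ and $G$ are locally quasiconvex.
\end{proof}

\section{Future Directions}\label{sec.questions}

\subsection{Groups without cubulations}

The cubulation is used to obtain the RFRS property, the Linnell skew field and a hierarchy. Problem~\ref{main.problem} remains open without it, and so does the conjecture on general lattices in $SO(n,1)$.

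\begin{problem}
Does every torsion-free hyperbolic group of cohomological dimension at least three contain a fibre?
\end{problem}

\subsection{Subgroup separability}

Theorem~\ref{thm:structure} produces fibred subgroups in every cubulated hyperbolic group of dimension at least three. Amalgams of fibred groups are a known source of non-separable subgroups.

\begin{problem}
If all finitely generated subgroups of a cubulated hyperbolic group $G$ are separable, is $\vcd G\leq3$?
\end{problem}

\end{document}
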